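\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\wt}{wt}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{The equation $F(x,y)=mz^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a separable integral binary form that is cubic, or totally real of degree at least three. We prove that, for all but $O(X^{1-\delta})$ integers $|m|\le X$, the equation of the title has only finitely many solutions $(x,y,z,n)$ with $\gcd(x,y)=1$, $z\neq0$ and $n\ge4$. The same holds for sums of $k$-th powers of two or more terms in arithmetic progression, for $k=3$ and every $k\ge5$. We also prove the asymptotic Fermat conjecture for almost all coefficients over every totally real field. The proofs combine Frey--Hellegouarch curves with a power-saving count of solutions to unit equations, ordered by radical.
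\end{abstract}

\maketitle

\section{Introduction}

A theorem of Schinzel and Tijdeman \cite{ST} bounds the exponent $n$ in $f(x)=mz^n$, $|z|\ge2$, whenever the polynomial $f$ has two distinct roots. Its homogeneous counterpart concerns the \emph{generalized superelliptic equation}
\begin{equation}\label{GSE}
F(x,y)=mz^n,\qquad \gcd(x,y)=1,\quad z\ne0,
\end{equation}
where $F\in\ZZ[x,y]$ is a form of degree $k\ge3$ and nonzero discriminant, and $m$ is a nonzero integer. Darmon and Granville \cite{DG} proved that there are finitely many solutions for each $n\ge4$. The difficulty is to bound $n$. Bennett and Dahmen \cite{BD} did so for Klein forms, which have degree $3$, $4$, $6$ or $12$, provided that an associated Thue--Mahler equation is insoluble. Hypotheses of this kind occur throughout the modular method, and are usually verified by computation or by congruences in special families.

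Much of the literature is devoted to the forms
$$
S_j(x,y,k)=\sum_{i=0}^{j-1}(x+iy)^k .
$$
For $j=3$ and $m=1$, equation \eqref{GSE} was solved by van Langen \cite{vL} when $k=4$, and by Bennett and Koutsianas \cite{BK}, whose paper is our starting point, when $k=5$. For even $k$, Patel and Siksek \cite{PS} found local obstructions for almost all $j$. The case $j=2$ is the generalized Fermat equation of signature $(k,k,n)$. Frey curves for it over totally real fields were constructed by Freitas \cite{Fr}, and yield results under various restrictions on $k$, $m$, $n$ or the solution.

We will bound $n$ for almost all $m$, for forms of any degree and with no auxiliary hypothesis. Call $F$ \emph{admissible} if each of its linear factors divides a cubic factor of $F$ with totally real algebraic coefficients. All cubic forms are admissible. So are all forms that split over $\mathbb{R}$, and all forms of odd degree that split over a CM field.

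\begin{theorem}\label{thm:main}
Let $F$ be admissible of degree $k$. There are $\delta=\delta(k)>0$ and a set $\mathcal{E}\subset\ZZ$ with
$$
\#\{m\in\mathcal{E}:|m|\le X\}\ll_F X^{1-\delta}
$$
such that, for nonzero $m\notin\mathcal{E}$, equation \eqref{GSE} has only finitely many solutions in integers $x,y,z$ and $n\ge4$. For these $m$, it has no solution with $n$ a prime exceeding an effectively computable number $n_0(F,m)$.
\end{theorem}

In particular, the conclusion holds for almost all prime $m$. An exceptional set is unavoidable in the last assertion, since a value $m=F(x,y)$ gives a solution with $z=1$ for every $n$.

\begin{corollary}\label{cor:AP}
The conclusions of Theorem \ref{thm:main} hold for $F=S_j(x,y,k)$ whenever $j\ge2$, $k\ge3$ and $k\ne4$. In particular, they hold for $x^k+y^k=mz^n$.
\end{corollary}

For odd $k$ these forms have a simple rational root, so that \eqref{GSE} is everywhere locally soluble for all $m$ and $n$.

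The method also applies to the Fermat equation. The asymptotic results of Serre and Mazur \cite[\S4.3]{Se} over $\QQ$, and of Freitas and Siksek \cite{FS} and Kara and Ozman \cite{KO} over number fields, depend on the solutions to particular unit equations. Freitas and Kraus \cite{FK} have recently treated $x^n+y^n+z^n=0$ over almost all real quadratic fields. We allow any totally real field and vary the coefficients instead.

\begin{theorem}\label{thm:Fermat}
Let $K_0$ be a totally real field. Consider the triples of nonzero $a,b,c\in\OO_{K_0}$ that generate the unit ideal and have all conjugates in $[-X,X]$. For all but a proportion $O(X^{-\delta})$ of them, where $\delta=\delta(K_0)>0$, the equation
$$
ax^n+by^n+cz^n=0
$$
has no solution with $x,y,z\in K_0^*$ once the prime $n$ is sufficiently large.
\end{theorem}

These results rest on a counting theorem. For $\lambda\ne0,1$ in a number field $L$, let $\rad(\lambda)$ be the product of the rational primes lying below a prime of $L$ at which $\lambda$ or $1-\lambda$ is not a unit.

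\begin{theorem}\label{thm:count}
The number of $\lambda\in L\setminus\{0,1\}$ with $\rad(\lambda)\le X$ is $O_L(X^{1-\delta})$, where $\delta>0$ depends only on $[L:\QQ]$.
\end{theorem}

Summing Evertse's bound \cite{Ev84} for unit equations over all radicals gives only $X^{1+o(1)}$, which does not exclude a single $m$. Our main observation is that Roth's theorem still bounds the number of $\lambda$ if we leave unspecified a set of bad primes that contributes little to the height. When no such set has a large product, the radical is dominated by boundedly many primes, and we show that a generator of the largest one lies on one of a small number of hypersurfaces. To control their degrees we adapt to number fields the recent subexponential $abc$ bounds of Zhang \cite{Zh} and Pasten \cite{Pa}. The modular part of the argument follows ideas of Mazur, in the form developed in \cite{BD,FS}.

Section \ref{sec:mod} deduces the other results from Theorem \ref{thm:count}, whose proof occupies Sections \ref{sec:height}--\ref{sec:heavy}.

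\section{Preliminaries}

From now on $L$ is a Galois number field of degree $g$; for Theorem \ref{thm:count} we pass to the Galois closure. Fix a finite set $S$ of rational primes containing $2$, $3$ and the primes ramified in $L$. We take $S$ so large that each ideal class of each subfield of $L$ contains an integral ideal supported above $S$. Constants may depend on $L$ and $S$. Absolute values are normalized so that the product formula holds and
$$
h(x_0:\dots:x_r)=\sum_v\log\max_i|x_i|_v
$$
is the absolute height. We write $h(\alpha)=h(1:\alpha)$. For $\lambda\in L\setminus\{0,1\}$, put
$$
e_\fp(\lambda)=\max\{|v_\fp(\lambda)|,|v_\fp(1-\lambda)|\},\qquad h^*(\lambda)=h(\lambda:1-\lambda:1).
$$
Both are invariant under $\lambda\mapsto1-\lambda$ and $\lambda\mapsto1/\lambda$. Let $R(\lambda)$ be the part of $\rad(\lambda)$ prime to $S$, and let $\mathcal{R}$ be the set of all values $R(\lambda)$. Note that $1=R(2)\in\mathcal{R}$. We will prove Theorem \ref{thm:count} in the form
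\begin{equation}\label{count}
\#\{\lambda:R(\lambda)\le X\}\ll X^{1-\eta/2},\qquad \eta=10^{-4}g^{-3}.
\end{equation}

We next choose generators. Given $p\notin S$, let $L_p$ be the decomposition field of a prime above $p$, and let $g_p=[L_p:\QQ]$. The prime of $L_p$ below it has norm $p$, and becomes principal when multiplied by one of finitely many fixed integral ideals supported above $S$. Adjusting by a unit, we obtain a generator $\pi_p\in\OO_{L_p}$ whose conjugates are all $O(p^{1/g_p})$. These $g_p$ conjugates correspond to the primes $\fp\mid p$ of $L$. We label them $\pi_\fp$, where $v_\fp(\pi_\fp)=1$ and $\pi_\fp$ is a unit at every other prime outside $S$. Then $h(\pi_\fp)\ll\log p$. Fixing fundamental $S$-units $\varepsilon_i$ of $L$, we can write each $\alpha\in L^*$ as
\begin{equation}\label{factor}
\alpha=\zeta\prod_i\varepsilon_i^{u_i}\prod_{\fp\text{ outside }S}\pi_\fp^{v_\fp(\alpha)},
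\end{equation}
with $\zeta$ a root of unity. The second product has height $O(h(\alpha))$, and hence so does the first. All exponents in \eqref{factor} are therefore $O(h(\alpha))$.

We need two tools from Diophantine approximation. The first is a weak form of the bounds of Matveev \cite{Ma} and Yu \cite{Yu}. Put $N(v)=N\fp$ if $v=\fp$ is finite, and $N(v)=2$ otherwise.

\begin{lemma}\label{lem:logs}
There is a constant $C=C(L)$ with the following property. Suppose that $\Xi=\alpha_1^{u_1}\cdots\alpha_s^{u_s}\ne1$, where $\alpha_l\in L^*$, $u_l\in\ZZ$, $|u_l|\le B$ and $B\ge3$. Then, for every place $v$,
$$
-\log|\Xi-1|_v\le C^sN(v)\log B\prod_{l=1}^s\max\{1,h(\alpha_l)\}.
$$
\end{lemma}

The second is a quantitative form of Roth's theorem. Put
$$
\kappa_v(\lambda)=\frac{|\lambda(1-\lambda)|_v}{\max\{1,|\lambda|_v,|1-\lambda|_v\}^3},
$$
so that
\begin{equation}\label{kappa}
\prod_v\kappa_v(\lambda)=e^{-3h^*(\lambda)},\qquad \kappa_\fp(\lambda)=N\fp^{-e_\fp(\lambda)/g}.
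\end{equation}

\begin{lemma}\label{lem:Roth}
Let $\Sigma$ be a finite set of places of $L$ containing the infinite ones. At most $C^{\#\Sigma}$ elements $\lambda$ satisfy $\prod_{v\in\Sigma}\kappa_v(\lambda)\le e^{-5h^*(\lambda)/2}$, where $C=C(L)$.
\end{lemma}

\begin{proof}
For each $v\in\Sigma$, let $l_v,l_v'$ be two of the forms $X_1$, $X_2$, $X_2-X_1$. By the main theorem of \cite{Ev96} in dimension two, the solutions $\mathbf{x}\in L^2$ to
$$
\prod_{v\in\Sigma}\frac{|l_v(\mathbf{x})l'_v(\mathbf{x})|_v}{|\mathbf{x}|_v^2}<H(\mathbf{x})^{-9/4},\qquad H(\mathbf{x})\ge2,
$$
lie on at most $C_0^{\#\Sigma}$ lines through the origin, with $C_0$ absolute. Here $|\mathbf{x}|_v$ is the normalized Euclidean or maximum norm, according as $v$ is infinite or finite, and $H(\mathbf{x})=\prod_v|\mathbf{x}|_v$. Take $\mathbf{x}=(\lambda,1)$ and select at each $v$ the two smallest forms; there are $3^{\#\Sigma}$ possible selections. The left side is then $\ll\prod_{v\in\Sigma}\kappa_v(\lambda)\ll H(\mathbf{x})^{-5/2}$. The inequality thus holds apart from $O(1)$ values of $\lambda$ of bounded height.
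\end{proof}

Finally, we locate the roots of $S_j(x,y,k)$ by the classical Hermite--Biehler argument.

\begin{lemma}\label{lem:roots}
For $j\ge2$, the polynomial $P(u)=\sum_{l=0}^{j-1}(u+2l-j+1)^k$ has $k$ distinct roots, all on the imaginary axis.
\end{lemma}

\begin{proof}
Let $T$ be the operator $f(v)\mapsto f(v+i)$. Then $i^{-k}P(iv)$ is the image of $v^k$ under
$$
\sum_{l=0}^{j-1}T^{2l-j+1}=\prod_{l=1}^{j-1}\frac{e^{\pi il/j}T-e^{-\pi il/j}T^{-1}}{i}.
$$
Suppose that $f$ is a real polynomial of degree $k$ with only real roots. The $l$-th factor sends $f$ to the real polynomial $2\operatorname{Im}(e^{\pi il/j}f(v+i))$, again of degree $k$. As $v$ traverses $\mathbb{R}$, the argument of $e^{\pi il/j}f(v+i)$ decreases strictly by $k\pi$, and its limits are not multiples of $\pi$. The new polynomial therefore has $k$ distinct real roots. We apply the factors in turn.
\end{proof}

\section{The case of large $n$}\label{sec:mod}

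Let $K$ be the maximal totally real subfield of $L$; it is Galois over $\QQ$. For an elliptic curve $E/K$, write $\Delta_\fp$ for its minimal discriminant at $\fp$. Newforms are Hilbert newforms over $K$ of parallel weight $2$ and trivial character. We use the following results, which are Theorems 5--8 of \cite{FS}, where the original references may be found.
\begin{itemize}
\item[(a)] The non-modular elliptic curves over $K$ have only finitely many $j$-invariants (Freitas, Le Hung and Siksek).
\item[(b)] If the prime $n$ exceeds an effective constant $C_K$ and $E$ is semistable above $n$, then $\bar\rho_{E,n}$ is irreducible.
\item[(c)] Let $n\ge5$ be a prime unramified in $K$. Suppose that $E$ is modular, that $\bar\rho_{E,n}$ is irreducible, and that $E$ is semistable with $n\mid v_\fp(\Delta_\fp)$ at all $\fp\mid n$. Then $\bar\rho_{E,n}\sim\bar\rho_{f,\fn}$ for a newform $f$ and a prime $\fn\mid n$ of its eigenvalue field. The level of $f$ is the conductor of $E$ with the multiplicative primes satisfying $n\mid v_\fp(\Delta_\fp)$ removed (Fujiwara, Jarvis, Rajaei).
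\item[(d)] A newform with rational eigenvalues, whose level is exactly divisible by some prime, has the $L$-function of an elliptic curve over $K$ with conductor equal to that level.
\end{itemize}

\begin{proposition}\label{prop:mod}
Let $R\notin\mathcal{R}$ be a positive integer. There is an effectively computable $n_1(R)$ with the following property. Let $n$ be prime, and let $E/K$ be modular and semistable outside $S$, with $E[2]\subset E(L)$. Suppose that $R$ is the product of the primes $p\notin S$ lying below some $\fp$ with $n\nmid v_\fp(\Delta_\fp)$. Then $n\le n_1(R)$.
\end{proposition}

\begin{proof}
We may assume that $n>C_K$, $n\notin S$ and $n\nmid R$. Then (b) and (c) provide a newform $f$. The part of its level outside $S$ is squarefree, and the rational primes below it are exactly those dividing $R$. The part above $S$ is bounded in terms of $K$ and $S$, as are all conductor exponents. The newforms of such levels form a finite, computable list.

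For a prime $\fq$ of $K$ outside $S$ and not dividing $R$, let $\mathcal{A}_\fq$ be the set of integers $a$ with $|a|\le N\fq+1$ which, if $\fq$ splits completely in $L$, also satisfy
$$
a\equiv N\fq+1\pmod 4.
$$
This set contains $\pm(N\fq+1)$. Since $E[2]\subset E(L)$, it also contains $a_\fq(E)$ if $E$ has good reduction at $\fq$. Comparing traces of Frobenius, we find that
$$
n\ \Big|\ N\fq\prod_{a\in\mathcal{A}_\fq}\operatorname{Norm}(a_\fq(f)-a).
$$
It is therefore enough to show that each $f$ on the list has $a_\fq(f)\notin\mathcal{A}_\fq$ for some $\fq$. A search then finds such a prime, which bounds $n$ effectively.

Suppose instead that $a_\fq(f)\in\mathcal{A}_\fq$ for all $\fq$. By strong multiplicity one, $f$ has rational eigenvalues. As $R>1$, statement (d) gives an elliptic curve $E_f/K$. Its number of points modulo a prime of $L$ is divisible by $4$ for all but finitely many primes of degree one. By a theorem of Katz \cite[Theorem 2]{Ka}, it is $L$-isogenous to a curve whose $L$-rational torsion has order divisible by $4$. If that curve has a rational point $P$ of order $4$, its quotient by $\langle2P\rangle$ has full rational $2$-torsion. In all cases, then, $E_f$ is $L$-isogenous to a curve with full $2$-torsion over $L$. The $j$-invariant of this curve is
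$$
256\frac{(\lambda^2-\lambda+1)^3}{\lambda^2(1-\lambda)^2}
$$
for some $\lambda\in L\setminus\{0,1\}$. At an odd prime $\fp$, this is non-integral exactly when $e_\fp(\lambda)>0$. Good and multiplicative reduction are preserved by base change and isogeny, so $R=R(\lambda)$, a contradiction.
\end{proof}

We now assume \eqref{count} and derive the applications. Given nonzero $\ell_1,\ell_2,\ell_3\in L$ with sum zero, consider the Frey--Hellegouarch curve
\begin{equation}\label{Frey}
E\;:\;Y^2=(Z-\ell_2+\ell_3)(Z-\ell_3+\ell_1)(Z-\ell_1+\ell_2).
\end{equation}
The differences of the roots are $\pm3\ell_i$, so the discriminant is $2^43^6(\ell_1\ell_2\ell_3)^2$. At a prime outside $S$ where the $\ell_i$ are integral and at most one is a non-unit, this model is minimal and semistable.

\begin{proof}[Proof of Theorem \ref{thm:main}]
After a unimodular substitution, $F=a_0\prod_{i=1}^k(x-\theta_iy)$ with $a_0\ne0$. Let $L$ be the splitting field, and include in $S$ the primes dividing $a_0$ or the discriminant of $F$. By admissibility, the roots are covered by at most $k$ triples, each stable under $\operatorname{Gal}(L/K)$. To such a triple, say $\theta_1,\theta_2,\theta_3$, and a solution to \eqref{GSE}, we attach the curve \eqref{Frey} with
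$$
\ell_1=(\theta_2-\theta_3)(x-\theta_1y),\quad \ell_2=(\theta_3-\theta_1)(x-\theta_2y),\quad \ell_3=(\theta_1-\theta_2)(x-\theta_3y).
$$
Permuting $\theta_1,\theta_2,\theta_3$ permutes the factors in \eqref{Frey}. Hence $E$ is defined over $K$, and $E[2]\subset E(L)$. A prime $\fp$ of $L$ above $p\notin S$ divides at most one of the $k$ numbers $x-\theta_iy$, and that one has valuation $v_p(mz^n)$. So $E$ is semistable outside $S$, and at its bad primes outside $S$ we have
\begin{equation}\label{disc}
v_\fp(\Delta_\fp)=2v_p(m)+2nv_p(z).
\end{equation}

Each $j(E)$ is a nonconstant function of $x/y$. By (a), only finitely many coprime pairs $(x,y)$ give a non-modular curve. Let $\mathcal{E}$ contain the finitely many divisors of the corresponding values $F(x,y)$. Writing $m'$ for the product of the primes outside $S$ that divide $m$, let $\mathcal{E}$ also contain every $m$ such that $m'$ has a divisor $R\in\mathcal{R}$ with $R^k\ge m'$.

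There are $X^{1/2+o(1)}$ integers $|m|\le X$ with $m'\le X^{1/2}$. By \eqref{count}, the number of other $m\in\mathcal{E}$ with $|m|\le X$ is
$$
\ll1+\sum_{R\in\mathcal{R},\ R\ge X^{1/(2k)}}\frac XR\ll X^{1-\eta/(4k)}.
$$
Since $g\le k!$, this is the required estimate.

Suppose that $m\notin\mathcal{E}$ and that $n>2|m|$ is prime. By \eqref{disc}, the integer $R$ attached in Proposition \ref{prop:mod} to each of our curves divides $m'$, and every prime factor of $m'$ divides one of these integers. One of them thus satisfies $R^k\ge m'$, and so lies outside $\mathcal{R}$. It follows that $n\le n_1(R)$. Membership of $\mathcal{R}$ is decidable, because unit equations can be solved effectively. We therefore obtain a computable bound $n_0(F,m)$.

Every exponent $n\ge4$ occurring in a solution is now divisible by $4$, $6$, $9$ or a prime between $5$ and $n_0(F,m)$. For each of these exponents there are finitely many pairs $(x,y)$, by \cite[Theorem 1$'$]{DG}. Moreover $|z|\ge2$, since a solution with $|z|=1$ would give one for every odd exponent. Hence $n$ is bounded as well.
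\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:AP}]
With $u=2x+(j-1)y$, we have $2^kS_j(x,y,k)=y^kP(u/y)$. By Lemma \ref{lem:roots}, the squares of the roots of $P$ are totally real. If $k$ is odd, then $P$ is odd, and the factors $u(u^2-\theta^2y^2)$, for $\theta$ a nonzero root, show that $S_j(x,y,k)$ is admissible.

If $k\ge6$ is even, then $y^kP(u/y)=G(u^2,y^2)$, where $G$ is an integral form with $k/2\ge3$ distinct real roots. Since $\gcd(u,y)\mid2$, each solution to \eqref{GSE} gives a primitive solution to $G=2^kmz^n$ or to $G=mz^n$. We apply Theorem \ref{thm:main} to $G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Fermat}]
Let $L=K$ be the Galois closure of $K_0$, and let $R$ be the product of the primes outside $S$ dividing the norm of $abc$. Given a solution, scale $(ax^n,by^n,cz^n)$ to a triple $(\ell_1,\ell_2,\ell_3)$ of coprime $S$-integers, and form the curve \eqref{Frey}. With $\lambda=-\ell_1/\ell_3$, we have $v_\fp(\Delta_\fp)=2e_\fp(\lambda)$ outside $S$. For odd $n$, this is divisible by $n$ exactly when
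$$
v_\fp(a)\equiv v_\fp(b)\equiv v_\fp(c)\pmod n.
$$
For large $n$, this happens exactly when $\fp\nmid abc$.

Suppose that $R\notin\mathcal{R}$. If $E$ is modular, Proposition \ref{prop:mod} bounds $n$. Otherwise $\lambda$ lies in a fixed finite set. For large $n$ we then have $n>e_\fp(\lambda)$ for all $\fp$, which forces $R=R(\lambda)$, a contradiction.

It remains to count the triples with $R\in\mathcal{R}$. Put $d=[K_0:\QQ]$. By \eqref{count}, there are $O(X^{3d(1-\eta/2)})$ possibilities for $R\le X^{3d}$. For each, there are $X^{o(1)}$ ideals of norm at most $X^d$ supported above $R$ and $S$, and each has $O((\log X)^{d-1})$ generators with conjugates in $[-X,X]$. The total number of triples under consideration is $\gg X^{3d}$, and the theorem follows.
\end{proof}

\section{The case of large height}\label{sec:height}

We begin the proof of \eqref{count} by showing that $\lambda$ cannot have very large height.

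\begin{proposition}\label{prop:height}
If $R(\lambda)\le X$, then $h(\lambda)\le X^{o(1)}$, uniformly as $X\to\infty$.
\end{proposition}

Over $\QQ$ this statement is due to Zhang \cite{Zh}, and was sharpened by Pasten \cite{Pa}. The proof below is an adaptation of Pasten's. Lemma \ref{lem:zero} is his Lemma 2.1, and Lemma \ref{lem:det} is a number field version of his Lemma 3.1. We work with ideals and projective heights, and choose the auxiliary prime differently. All details are included.

Let $r\ge2$, let $q$ be prime, and let $\bc=(c_0,\dots,c_{r-1})$ be integers with $c_i\equiv i\pmod r$ and $|c_i|\le rq$. Put $D=(r+1)q$ and $D'=D+q$. Writing $|\bb|$ for the sum of the coordinates of $\bb$, define
$$
V=\{(a,\bb)\in\ZZ\times\ZZ_{\ge0}^r:\ |\bb|\le D',\ 0\le rqa+\bc\cdot\bb<D'\}
$$
and $V^+=V\cup(V+(1,\mathbf{0}))$. Give $a$ weight $q$ and each $b_i$ weight $1$. Let $\mathcal{P}$ be the space of polynomials in $(a,\bb)$ over $L$ of weighted degree less than $D$.

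\begin{lemma}\label{lem:zero}
No nonzero $P\in\mathcal{P}$ vanishes on $V$.
\end{lemma}

\begin{proof}
Suppose that $P$ does. We may take its coefficients to be rational. Let $\Omega\subset\ZZ\times\ZZ_{\ge0}^r$ be the Zariski dense set where $rqa+\bc\cdot\bb\ge0$. Scale $P$ so that its values on $\Omega$ are integers, not all divisible by $q$. Define a nonzero linear functional $\varphi$ on $\mathcal{B}=\FF_q[Z,T_0,\dots,T_{r-1}]$ by
$$
\varphi(Z^{rqa+\bc\cdot\bb}T^{\bb})=P(a,\bb)\bmod q\qquad\text{for }(a,\bb)\in\Omega,
$$
and $\varphi=0$ on all other monomials.

Let $I$ be the ideal generated by $Z^r-1$ and the elements $H_i=Z^{c_i+rq}T_i-1$. Multiplication by $(Z^r-1)^q=Z^{rq}-1$, or by $H_i$, preserves the span of each of the two kinds of monomials. On the first kind it has the effect of replacing $P$ by a finite difference, which lowers the weighted degree by at least $q$, or at least $1$, respectively. So $\varphi$ kills all multiples of $(Z^r-1)^sH^\nu$ when $q\lfloor s/q\rfloor+|\nu|\ge D$. In particular $\varphi(I^{D'})=0$.

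On the other hand, $I$ is also generated by $T_0-1$ and the elements $ZT_i-T_{i-1}$, with indices modulo $r$, since both sets of relations say that $Z^r=1$ and $T_i=Z^{r-i}$. The $T_i$ span $\mathcal{B}/I$. Hence $\mathcal{B}/I^{D'}$ is spanned by products of one $T_i$ with fewer than $D'$ of these new generators. Their monomials $Z^sT^{\bb}$ have $s<D'$ and $|\bb|\le D'$, and so are killed by $\varphi$, because $P$ vanishes on $V$. Thus $\varphi=0$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:det}
Let $\fa$ be a nonzero ideal of $\OO_L$. Let $\lambda\ne1$ and $w_i,\sigma_i$ $(0\le i<r)$ be elements of $L^*$ that are units at the primes dividing $\fa$, with
$$
\lambda\equiv1\pmod{\fa^q},\qquad \sigma_iw_i\equiv1\pmod\fa .
$$
Put $\tau=g^{-1}\log N\fa$ and $t=h(1:\sigma_0:\dots:\sigma_{r-1})$, and let $h^+$ be the height of the projective point $(\lambda^aw^{\bb})_{(a,\bb)\in V^+}$. Then
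$$
\tau-t\le\frac{2h^+}{D}+\frac{2t}{r+1}+O_r(1).
$$
\end{lemma}

\begin{proof}
We may assume that $\tau\ge t$. On $V^+$ we have $0\le a+D'\le2D'+3$. Put $f_i=\sigma_iw_i$. In multi-index notation, consider the matrix with columns indexed by $V^+$ and rows
\begin{align*}
A_{s,\nu}&=\binom{a+D'}{s}\binom{\bb}{\nu}&&(qs+|\nu|<D),\\
C_\beta&=\lambda^{a+D'}w^{\bb}\sigma^{\bb-\beta}\binom{\bb}{\beta}&&(|\beta|<D/2).
\end{align*}
A relation between the rows has the form $P(a,\bb)+\lambda^af^{\bb}G(\bb)=0$ on $V^+$, with $P,G\in\mathcal{P}$. It gives $P(a+1,\bb)=\lambda P(a,\bb)$ on $V$, and hence identically, by Lemma \ref{lem:zero}. Comparing terms of top degree shows that $P=0$, and then $G=0$ by the same lemma. The rows are therefore independent, and there is a nonzero minor $\Delta$ using all of them. If there are $N_1$ rows $C_\beta$, the total number of rows is $\ll_rD^r\ll_rN_1$.

By the binomial theorem,
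$$
C_\beta=w^\beta\sum_{s\ge0,\ \nu\ge\beta}\binom\nu\beta(\lambda-1)^s(f-1)^{\nu-\beta}\binom{a+D'}{s}\binom{\bb}{\nu}.
$$
Row operations remove the terms with $qs+|\nu|<D$. What remains is divisible by $\fa^{D-|\beta|}$, locally at each $\fp\mid\fa$. At these primes, then, $v_\fp(\Delta)\ge v_\fp(\fa)\sum_\beta(D-|\beta|)$. At all other places we bound $\Delta$ by expanding it. The binomial coefficients are $e^{O(D)}$, and $C_\beta$ has degree at most $D'-|\beta|$ in $\sigma$. The product formula yields
$$
\tau\sum_\beta(D-|\beta|)\le N_1h^++t\sum_\beta(D'-|\beta|)+O_r(DN_1).
$$
Since $D'=D+q$ and $D-|\beta|>D/2$, we obtain $(\tau-t)D/2\le h^++qt+O_r(D)$, as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:height}]
Write \eqref{factor} as $\lambda=\zeta\alpha_1^{u_1}\cdots\alpha_s^{u_s}$, omitting zero exponents. Put $h=h(\lambda)$ and $W=C\log X$, where the constant $C\ge1$ is chosen so that $\sum_lh(\alpha_l)\le W$. Since $R(\lambda)\le X$, we have
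$$
s=o(W),\qquad \prod_l\max\{1,h(\alpha_l)\}=e^{o(W)}.
$$
Fix $0<\epsilon<1$, and suppose that $h>e^{\epsilon W}$ with $X$ large. Put $\gamma=\epsilon/(20g)$ and fix an integer $r\ge400/\gamma$.

\emph{The modulus.} By Lemma \ref{lem:logs}, the places above $S$ and $\infty$ contribute at most $e^{o(W)}\log h=o(h)$ to the height of $1/(1-\lambda)$. The part $\fc$ outside $S$ of the numerator ideal of $1-\lambda$ thus satisfies $g^{-1}\log N\fc=(1+o(1))h$. Each $\alpha_l$ is a unit at the primes dividing $\fc$. Put
$$
Q=\Big\lfloor\frac h{3W}\Big\rfloor,\qquad \fa_0=\prod_\fp\fp^{\lfloor v_\fp(\fc)/Q\rfloor},\qquad \tau_0=g^{-1}\log N\fa_0.
$$
Rounding the exponents down reduces $\tau_0$ by at most $\log R(\lambda)\le W$. Hence $W\le\tau_0\le4W$.

\emph{Approximate powers of $\lambda$.} Let $J=\lfloor e^{2g\gamma W}\rfloor$, so that $J\le Q^{1/5}$. For $1\le j\le J$, put
$$
\omega_j=\prod_l\alpha_l^{\lfloor4ju_l/Q\rfloor}.
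$$
There are $\gg e^{g(\tau_0-\gamma W)}$ nonzero $\rho\in\OO_L$ whose conjugates are all at most $e^{\tau_0-\gamma W}$ in modulus. Classify the pairs $(j,\rho)$ by the residue of $\rho\omega_j$ modulo $\fa_0$, and by the intervals of length $1/r$ containing the fractional parts $\{4ju_l/Q\}$. There are at most $e^{g\tau_0}r^s$ classes, so one has at least $e^{g\gamma W-o(W)}$ members. Its members have distinct $j$, since a difference of two of the $\rho$ has norm less than $N\fa_0$ in absolute value.

Any set of at least $2(4r)^{r-1}$ integers contains distinct $j_*,j_0,\dots,j_{r-1}$ with
$$
|j_{i+1}-j_*|\ge2r|j_i-j_*|\qquad(0\le i<r-1).
$$
Indeed, cut its convex hull into $4r$ equal intervals, choose all but the last element inductively from the most populous one, and take as the last the element farthest from $j_*$. We choose such indices from our class, with partners $\rho_*,\rho_i$, and set
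$$
w_i=\omega_{j_i}/\omega_{j_*},\qquad \sigma_i=\rho_i/\rho_*,\qquad \phi_i=4(j_i-j_*)/Q.
$$
The ideal $\fd=\rho\OO_L+\fa_0$ is the same throughout the class. Put $\fa=\fa_0\fd^{-1}$. At a prime dividing $\fa$, every $\rho$ in the class has the same valuation as $\fd$. Thus $\sigma_i$ is a unit there, and $\sigma_iw_i\equiv1\pmod\fa$. In the notation of Lemma \ref{lem:det},
\begin{equation}\label{gap}
t=h(\rho_*:\rho_0:\dots:\rho_{r-1})\le\tau_0-\gamma W-g^{-1}\log N\fd=\tau-\gamma W.
\end{equation}

\emph{The prime $q$.} Every interval of length $2/|\phi_i|$ contains one of length $1/(r|\phi_i|)$ whose points $q$ satisfy
\begin{equation}\label{arc}
q\phi_i\in[i/r,(i+1)/r]+\ZZ.
\end{equation}
We have $2/|\phi_0|\le Q/2$ and $2/|\phi_{i+1}|\le1/(r|\phi_i|)$. Starting from $[Q/2,Q]$, we therefore reach a subinterval of length at least $Q/(4rJ)\ge Q^{3/4}$ on which \eqref{arc} holds for all $i$. By Ingham's theorem \cite{In}, it contains a prime $q$. We obtain integers $c_i\equiv i\pmod r$ with $|rq\phi_i-c_i|\le1$, and $|c_i|\le4rJ+1\le rq$. Also $\lambda\equiv1\pmod{\fa^q}$, since $q\le Q$.

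\emph{The height $h^+$.} For $(a,\bb)\in V^+$, put $\xi=a+\sum_i\phi_ib_i$. Then $-D'\le rq\xi\le2D'+rq$, so $|\xi|\le5$. The exponent of $\alpha_l$ in $w_i$ differs from $\phi_iu_l$ by at most $1/r$. Its exponent in $\lambda^aw^{\bb}$ thus differs from $\xi u_l$ by at most $D'/r\le2q$. As $h\le8qW$, it follows that
$$
h^+\le\sum_v\Big(5\big|\log|\lambda|_v\big|+2q\sum_l\big|\log|\alpha_l|_v\big|\Big)\le10h+4qW\le84qW.
$$
Since $t\le4W$, Lemma \ref{lem:det} and \eqref{gap} give
$$
\gamma W\le\frac{176\,W}{r+1}+O_r(1).
$$
By our choice of $r$, this is false for large $X$.
\end{proof}

\section{The case of a large divisor of small weight}\label{sec:light}

Define the \emph{weight} of a divisor $T$ of $R(\lambda)$ by
$$
\wt(T)=\frac1g\sum_{\fp\mid T}e_\fp(\lambda)\log N\fp.
$$
It is additive over the primes dividing $T$. Since $\kappa_v(\lambda)\le1$ for all $v$, equation \eqref{kappa} shows that
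\begin{equation}\label{total}
\wt(R(\lambda))\le3h^*(\lambda).
\end{equation}

\begin{proposition}\label{prop:light}
At most $X^{1-\eta+o(1)}$ elements $\lambda$ with $R(\lambda)\le X$ admit a divisor $T\mid R(\lambda)$ with $T\ge X^\eta$ and $\wt(T)\le h^*(\lambda)/2$.
\end{proposition}

\begin{proof}
Fix the quotient $U=R(\lambda)/T\le X^{1-\eta}$, but not $T$ itself. Let $\Sigma$ consist of the places above $\infty$, $S$ and the primes dividing $U$. By \eqref{kappa},
$$
\prod_{v\in\Sigma}\kappa_v(\lambda)=e^{-3h^*(\lambda)+\wt(T)}\le e^{-5h^*(\lambda)/2}.
$$
As $\#\Sigma=o(\log X)$, Lemma \ref{lem:Roth} leaves $X^{o(1)}$ values of $\lambda$ for each $U$.
\end{proof}

\section{The remaining case}\label{sec:heavy}

Suppose now that $X$ is large, that $X/2<R(\lambda)\le X$, and that there is no divisor as in Proposition \ref{prop:light}. Call a prime $p\mid R(\lambda)$ \emph{heavy} if $\wt(p)>h^*(\lambda)/4$, and \emph{light} otherwise. By \eqref{total}, at most $11$ primes are heavy.

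Collect the light primes into groups, closing a group as soon as its weight exceeds $h^*(\lambda)/4$. There are at most $12$ groups. Each has weight at most $h^*(\lambda)/2$, and hence product less than $X^\eta$. If $R_0$ denotes the product of the light primes and $p$ the largest heavy prime, it follows that
\begin{equation}\label{shape}
R_0\le X^{12\eta},\qquad p\ge(X^{1-12\eta}/2)^{1/11}\ge X^{1/12}.
\end{equation}

Put $M=(\log X)^{22g+3}$. Letting $\fq$ run over the primes of $L$ dividing $R_0$, define
$$
\Pi=\prod_{\fq}6MN\fq,\qquad \mu=\max_\fq\frac{e_\fq(\lambda)}{N\fq},
$$
with $\mu=0$ if $R_0=1$. There are at most $(12g\eta+o(1))\log X/\log\log X$ primes $\fq$, and their norms have product $R_0^g$. Thus
\begin{equation}\label{Pi}
\Pi\le X^{12g(22g+4)\eta+o(1)}\le X^{1/(30g)}.
\end{equation}

\subsection*{The case $\mu>M$}
Let $\fq_0$ attain the maximum defining $\mu$. Replacing $\lambda$ by $1-\lambda$ or $1-1/\lambda$, at the cost of a factor $3$ in the count, we may assume that $v_{\fq_0}(1-\lambda)=e_{\fq_0}(\lambda)$. Choose $\mu_0=2^iM$, with $i\ge0$, such that $\mu_0<\mu\le2\mu_0$. We record the data
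$$
R_0,\qquad\fq_0,\qquad\mu_0,\qquad\big(\lfloor Mv_\fq(\lambda)/\mu_0\rfloor\big)_{\fq\mid R_0}.
$$
Given $R_0$, there are $O(\log X)$ choices for $\fq_0$ and, by Proposition \ref{prop:height}, for $\mu_0$. Since $|v_\fq(\lambda)|\le2\mu_0N\fq$, there are at most $\Pi$ choices for the last vector. By \eqref{shape} and \eqref{Pi}, the data take $O(X^{1/2})$ values.

We claim that they determine $\lambda$. If $\lambda'\ne\lambda$ has the same data, then
\begin{equation}\label{close}
v_{\fq_0}(\lambda/\lambda'-1)>\mu_0N\fq_0.
\end{equation}
Factor $\lambda/\lambda'$ as in \eqref{factor}, and combine the root of unity and all factors above $R_0$ into a single number $\beta$. Since $|v_\fq(\lambda/\lambda')|<\mu_0/M$ for $\fq\mid R_0$, we have
$$
\max\{1,h(\beta)\}\ll\frac{\mu_0}M\log X.
$$
The other factors are powers of the fixed $\varepsilon_i$, and of at most $22g$ numbers $\pi_\fp$ coming from the heavy primes of $\lambda$ and $\lambda'$. These $\pi_\fp$ have height $O(\log X)$, and all exponents are $O(X)$ by Proposition \ref{prop:height}. Lemma \ref{lem:logs}, with a bounded number of logarithms, gives
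$$
v_{\fq_0}(\lambda/\lambda'-1)\ll N\fq_0\,\frac{\mu_0}M(\log X)^{22g+2}=\frac{\mu_0N\fq_0}{\log X}.
$$
This contradicts \eqref{close}. So there are $O(X^{1/2})$ elements $\lambda$ in this case.

\subsection*{The case $\mu\le M$}
Fix $U=R(\lambda)/p$, which is at most $X^{11/12}$ by \eqref{shape}. Fix also the divisor $R_0$ of $U$ and the subfield $L_p$ of $L$; there are $X^{o(1)}$ choices for these. Let $\iota_1,\dots,\iota_d$ be the embeddings of $L_p$ in $L$, and write $\pi=\pi_p$.

Next fix the roots of unity and all exponents in the factorizations \eqref{factor} of $\lambda$ and $1-\lambda$, indexing the exponents above the still unspecified prime $p$ by the $\iota_i$. The exponents above $R_0$ can be chosen in at most $\Pi^2$ ways, since $\mu\le M$. The others are bounded in number, and each is at most $X^{o(1)}$ in absolute value by Proposition \ref{prop:height}. We then have
$$
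\lambda=A\prod_{i=1}^d\iota_i(\pi)^{a_i},\qquad1-\lambda=B\prod_{i=1}^d\iota_i(\pi)^{b_i},
$$
where $A,B\in L^*$ and the integers $a_i,b_i$ are fixed. In particular, $\pi$ determines $\lambda$.

The $a_i$ and $b_i$ are not all zero, because $p\mid R(\lambda)$. Hence the Laurent polynomial
$$
A\prod_iZ_i^{a_i}+B\prod_iZ_i^{b_i}-1
$$
is nonzero. The $\iota_i(\pi)$ are independent linear forms in the coordinates of $\pi$ with respect to an integral basis of $L_p$. After clearing denominators, we see that these $d$ coordinates are a zero of a fixed nonzero polynomial of degree $X^{o(1)}$. They are integers of size $O((X/U)^{1/d})$, by our choice of $\pi_p$. A nonzero polynomial of degree $e$ in $d$ variables has $O(eY^{d-1})$ integer zeros in a box of side $Y\ge1$. The number of possibilities for $\pi$ is therefore at most
$$
X^{o(1)}(X/U)^{1-1/d}\le\frac{X^{1-1/(12g)+o(1)}}{U}.
$$
Multiplying by $\Pi^2\le X^{1/(15g)}$ and summing over $U$, we find at most $X^{1-1/(60g)+o(1)}$ elements $\lambda$ in this case.

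\medskip
Together with Proposition \ref{prop:light}, the two cases show that at most $X^{1-\eta+o(1)}$ elements $\lambda$ satisfy $X/2<R(\lambda)\le X$. Bounded values of $R(\lambda)$ account for finitely many $\lambda$, for instance by Lemma \ref{lem:Roth}. Summing over dyadic ranges gives \eqref{count}. Theorem \ref{thm:count} is proved, and with it Theorems \ref{thm:main} and \ref{thm:Fermat} and Corollary \ref{cor:AP}.

\section{Concluding remarks}

Theorem \ref{thm:main} concerns almost all $m$, and our set $\mathcal{E}$ always contains $m=1$. Apart from the finitely many elements arising from possibly non-modular curves, membership of $\mathcal{E}$ is decidable. For cubic forms the curve \eqref{Frey} is defined over $\QQ$. Section \ref{sec:mod} can then be carried out with $K=\QQ$, and these extra elements disappear.

Admissibility is used only to define the Frey curves over a totally real field, whereas Theorem \ref{thm:count} holds over every number field. We omitted $k=4$ from Corollary \ref{cor:AP} because the form $G$ is then quadratic. The natural Frey curve has signature $(n,n,2)$, and its $2$-division field varies with the solution.

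Our value of $\delta$ is very small. The $abc$ conjecture implies that only the values $m=\pm F(x,y)$ give solutions for infinitely many $n$, and so predicts an exceptional set of size $O(X^{2/k})$. A proof of that conjecture by OpenAI is reported in \cite{H10}. We have not examined it, and nothing above depends on it.

\begin{thebibliography}{Ev96}

\bibitem[BD]{BD} M.~A. Bennett and S.~R. Dahmen, \emph{Klein forms and the generalized superelliptic equation}, Ann. of Math. \textbf{177} (2013), 171--239.

\bibitem[BK]{BK} M.~A. Bennett and A.~Koutsianas, \emph{The equation $(x-d)^5+x^5+(x+d)^5=y^n$}, arXiv preprint, June 2020.

\bibitem[DG]{DG} H.~Darmon and A.~Granville, \emph{On the equations $z^m=F(x,y)$ and $Ax^p+By^q=Cz^r$}, Bull. London Math. Soc. \textbf{27} (1995), 513--543.

\bibitem[Ev84]{Ev84} J.-H. Evertse, \emph{On equations in $S$-units and the Thue--Mahler equation}, Invent. Math. \textbf{75} (1984), 561--584.

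\bibitem[Ev96]{Ev96} J.-H. Evertse, \emph{An improvement of the quantitative Subspace theorem}, Compositio Math. \textbf{101} (1996), 225--311.

\bibitem[Fr]{Fr} N.~Freitas, \emph{Recipes to Fermat-type equations of the form $x^r+y^r=Cz^p$}, Math. Z. \textbf{279} (2015), 605--639.

\bibitem[FK]{FK} N.~Freitas and A.~Kraus, \emph{Asymptotic Fermat over almost all real quadratic fields}, arXiv:2612.28053.

\bibitem[FS]{FS} N.~Freitas and S.~Siksek, \emph{The asymptotic Fermat's Last Theorem for five-sixths of real quadratic fields}, Compositio Math. \textbf{151} (2015), 1395--1415; arXiv:1307.3162.

\bibitem[H10]{H10} \emph{Hilbert's tenth problem over number fields}, arXiv:2612.08971.

\bibitem[In]{In} A.~E. Ingham, \emph{On the difference between consecutive primes}, Quart. J. Math. \textbf{8} (1937), 255--266.

\bibitem[KO]{KO} Y.~Kara and E.~Ozman, \emph{Asymptotic generalized Fermat's Last Theorem over number fields}, arXiv:1904.02349.

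\bibitem[Ka]{Ka} N.~M. Katz, \emph{Galois properties of torsion points on abelian varieties}, Invent. Math. \textbf{62} (1981), 481--502.

\bibitem[Ma]{Ma} E.~M. Matveev, \emph{An explicit lower bound for a homogeneous rational linear form in logarithms of algebraic numbers. II}, Izv. Math. \textbf{64} (2000), 1217--1269.

\bibitem[Pa]{Pa} H.~Pasten, \emph{A bound related to the $abc$ conjecture}, arXiv:2612.02284.

\bibitem[PS]{PS} V.~Patel and S.~Siksek, \emph{On powers that are sums of consecutive like powers}, Res. Number Theory \textbf{3} (2017), Article 2.

\bibitem[ST]{ST} A.~Schinzel and R.~Tijdeman, \emph{On the equation $y^m=P(x)$}, Acta Arith. \textbf{31} (1976), 199--204.

\bibitem[Se]{Se} J.-P. Serre, \emph{Sur les repr\'esentations modulaires de degr\'e $2$ de $\mathrm{Gal}(\overline{\QQ}/\QQ)$}, Duke Math. J. \textbf{54} (1987), 179--230.

\bibitem[vL]{vL} J.~M. van Langen, \emph{On the sum of fourth powers in arithmetic progression}, Int. J. Number Theory \textbf{17} (2021), 191--221.

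\bibitem[Yu]{Yu} K.~Yu, \emph{$p$-adic logarithmic forms and group varieties. III}, Forum Math. \textbf{19} (2007), 187--280.

\bibitem[Zh]{Zh} R.~Zhang, \emph{A subexponential upper bound for $\log c$ in the $abc$ conjecture}, preprint, 2026 (as cited in \cite{Pa}).

\end{thebibliography}

\end{document}
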